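\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\title{Linear lower bounds for the parametric dimension over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parametric dimension of a finite group $G$ over a number field $K$ counts the parameters needed to obtain all $G$-extensions of $K$ by specialization. K\"onig and Neftin proved that its local analogue never exceeds $2$, and expected the parametric dimension itself to be unbounded. We deduce this from the weak Bombieri--Lang conjecture, with the correct order of growth: the parametric dimensions of $S_n$ and of $(\mathbb Z/p)^n$, for fixed $p$, grow linearly in $n$. The proof combines a form of Hilbert's irreducibility theorem for arbitrary morphisms with a linear bound on the rank of elementary abelian $p$-groups acting on varieties without quotients of general type.
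\end{abstract}
\maketitle

\section{Introduction and main results}

Let $K$ be a number field and $E/F$ a finite Galois extension of finitely generated fields over $K$. A \emph{specialization} of $E/F$ is its residue extension $L/K$ at a valuation of $F$ which is trivial on $K$ and has residue field $K$. The \emph{parametric dimension} $\pd_K(G)$ of a finite group $G$ is the least $d$ with the following property (see \cite{KN1}, \cite[Appendix A]{KN2}):

\smallskip
(P) There are finitely many Galois extensions $E_i/F_i$ of transcendence degree $\le d$ over $K$, with groups embedding into $G$, whose specializations include every Galois extension of $K$ with group embedding into $G$.
\smallskip

This number lies between two better understood invariants. Asking for the extensions of all overfields of $K$ gives the essential dimension $\ed_K(G)$, which is at least the rank of any abelian subgroup \cite{BR}. Asking for the extensions of almost all completions of $K$ gives the local dimension $\ld_K(G)$. K\"onig and Neftin \cite{KN1} proved that $\ld_K(G)\le 2$ for every $G$. For groups such as $S_n$ they even found a two-parameter family solving all Grunwald problems outside a finite set of primes.

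The inequality $\pd_K(G)\ge2$ is known for many groups \cite{KL,KLN}. Over $\qq$, the classification of groups of local dimension $1$ in \cite{KN2} leads to it for all $G$ outside a short list. Since $\ld_K(G)\le2$, such local arguments can go no further. K\"onig and Neftin \cite[\S1]{KN1} nevertheless expect a positive answer to the following.

\begin{question}\label{q}
For a fixed number field $K$, is $\pd_K(G)$ unbounded as $G$ varies?
\end{question}

We answer Question \ref{q}, assuming the weak Bombieri--Lang conjecture over $K$:

\smallskip
(BL) The $K$-points of a positive-dimensional $K$-variety of general type are not Zariski dense.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $K$ be a number field satisfying {\rm(BL)}, let $p$ be a prime, and let $G$ be a finite group containing $(\mathbb Z/p)^n$. Then
$$\pd_K(G)\ge c\,p^{-6}\,n.$$
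\end{theorem}

For fixed $p$ this is optimal up to a constant factor, since $\ed_K((\mathbb Z/p)^n)\le pn$. For symmetric groups, the extensions with full group already force linear growth.

\begin{theorem}\label{thm:sn}
There is an absolute constant $c'>0$ with the following property. Let $K$ be a number field satisfying {\rm(BL)} and let $n\ge5$. If every Galois extension of $K$ with group $S_n$ is a specialization of one of finitely many Galois extensions of transcendence degree $\le d$ over $K$, then $d\ge c'n$. In particular,
$$c'n\le \pd_K(S_n)\le \ed_K(S_n)\le n-3.$$
\end{theorem}

The last inequality is from \cite{BR}.

\begin{remark}
Both theorems are conditional on (BL). A proof of (BL) was announced by Alp\"oge in December 2026, as reported in \cite{Unif}; we make no use of this announcement. Among the results we quote are two recent preprint theorems: the existence of good minimal models \cite{OAI,HJL}, and the RCD property of singular Ricci-flat K\"ahler metrics \cite{GSS}. Both are stated in Section \ref{sec:prelim} and used only in Section \ref{sec:general}. Our bounds give nothing for groups of bounded rank, such as cyclic groups.
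\end{remark}

The proof has an arithmetic and a geometric half. The arithmetic half, Theorem \ref{thm:hit}, concerns a morphism to a rational variety which is surjective on rational points. Under (BL), its generic fiber must contain a subvariety dominating no positive-dimensional variety of general type. This is an arithmetic analogue of the pseudo-sections of Graber--Harris--Mazur--Starr \cite{GHMS}. The closest earlier result is due to Bresciani \cite{Bre}, who followed a strategy of Tao and treated families over $\pp^1$ in which all subvarieties of the generic fiber are of general type. From there we take the idea of making the total space of general type by a base change and then inducting on the fiber dimension. To remove the hypothesis on subvarieties, we use base changes whose fibers are complete intersections of large dimension.

The geometric half, Theorem \ref{thm:rank}, does not use (BL). It bounds the rank of an elementary abelian $p$-group acting on such a subvariety. For rationally connected varieties a sharp bound is due to Koll\'ar and Zhuang \cite{KZ}. As they point out, their method gives no bound when $\chi(\mathcal O)=0$, for instance for Calabi--Yau threefolds. We treat Calabi--Yau varieties through their Ricci-flat metrics. That Ricci curvature bounds control numbers of generators goes back to Kapovitch--Wilking \cite{KW}, see also \cite{SZ}; those bounds are ineffective. We get a linear bound by combining the Fisher metric of the heat kernel, studied by Ge \cite{Ge} and Chow--Koirala \cite{CK}, with the theorem of Gowers--Green--Manners--Tao \cite{GGMT} on Marton's conjecture.

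Section \ref{sec:obs} proves these two results, and Section \ref{sec:proof} combines them. Appendix \ref{app} extends Theorem \ref{thm:sn} to the solutions of a single Grunwald problem.

\section{Preliminaries}\label{sec:prelim}

All fields have characteristic $0$, and varieties are geometrically integral. Thin sets are as in \cite[Chapter 3]{Ser}.

\subsection{Specializations and torsors}

The following lemma replaces arbitrary valuations by points of a scheme of finite type.

\begin{lemma}\label{lem:model}
Let $A$ be a finite group, and let $E_i/F_i$ be finitely many Galois extensions of transcendence degree $\le d$ over $K$. There is a quasi-projective $K$-scheme $U$ of dimension $\le d$ with a free $A$-action such that the following holds. For every specialization $L/K$ of some $E_i/F_i$ and every isomorphism $A\cong\Gal(L/K)$, there is an equivariant $K$-morphism $\Spec L\to U$.
\end{lemma}

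\begin{proof}
Let $w$ be a valuation of $E_i$ giving rise to $L$, with decomposition group $D$ and inertia group $I$. Then $E_i^I/E_i^D$ has group $D/I=\Gal(L/K)$. The restriction of $w$ to $E_i^I$ is invariant under this group, has residue field $L$, and has the same value group as the restriction to $E_i^D$. There are only finitely many choices of $i,D,I$ and $A\cong D/I$. It therefore suffices to treat one $A$-extension $E/F$ and the $A$-invariant valuations $w$ with $w(E^\times)=w(F^\times)$.

Choose a smooth projective model $X$ of $E$ with a regular $A$-action which is free outside an $A$-stable simple normal crossings divisor $\Sigma$. Let $S_k$ be the locus of points lying on exactly $k$ components of $\Sigma$. Let $U_k$ be the open part of the normal bundle of $S_k$ formed by the vectors tangent to none of these components, and put $U=\coprod_{k\ge0} U_k$. Suppose $g\in A$ fixes a geometric point $(x,v)$ of $U_k$. Then $v$ lifts to a $g$-invariant tangent vector, which is tangent to the smooth fixed locus $X^g$. Hence $X^g\not\subseteq\Sigma$ and $g=1$. So the action on $U$ is free.

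Given $w$, choose $\pi_\gamma\in F$ of value $\gamma$ for each $\gamma\in w(F^\times)$. Let $z_1,\dots,z_k$ be local equations of the components of $\Sigma$ through the center of $w$. Sending $z_j$ to the residue of $z_j/\pi_{w(z_j)}$ defines an $L$-point of $U_k$. This point does not depend on the choice or the order of the $z_j$, so it is equivariant.
\end{proof}

\subsection{Birational geometry}

We use the following results, stated over $\cc$.

\begin{itemize}
\item[(B1)] Subvarieties through a very general point of a variety of general type are of general type. A fibration whose base and general fiber are of general type has total space of general type \cite{Vie}.
\item[(B2)] For a fibration $g:S\to\pp^1$ with $S$ smooth and projective, each $g_*\omega_{S/\pp^1}^{\otimes\nu}$, $\nu\ge1$, is a sum of line bundles of degree $\ge0$ \cite{Vie}.
\item[(B3)] Let $X\to Y$ be a fibration of smooth projective varieties, and $\Delta$ a $\qq$-divisor on $X$ with simple normal crossings and coefficients in $[0,1)$. If $K_X+\Delta$ is big on the general fiber, then $K_{X/Y}+\Delta$ is pseudo-effective \cite{BP}, \cite[\S3]{CP}.
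\item[(B4)] A projective klt pair $(Y,\Delta)$ with $K_Y+\Delta$ pseudo-effective has a good minimal model \cite{OAI}, \cite[Theorem 1.1]{HJL}.
\item[(B5)] An abelian $p$-group acting faithfully on a smooth projective rationally connected variety of dimension $d$ has rank $\le 2d$ \cite{KZ}.
\end{itemize}

Say that a variety $V$ over a field $k$ satisfies $(N_d)$ if $V_{\bar k}$ has no dominant rational map to a variety of general type of dimension between $1$ and $d$. Say that it satisfies $(N)$ if this holds for all $d$, or equivalently for $d=\dim V$. These properties pass to images under dominant rational maps. By spreading out, they are unaffected by extension of the ground field.

\begin{lemma}\label{lem:N}
\begin{itemize}
\item[a)] Let $Z\to Y$ be a dominant morphism of varieties whose generic fiber is a variety. If $Y$ and the generic fiber satisfy $(N_d)$, then so does $Z$.
\item[b)] A smooth complete intersection $Y\subset\pp^r$ of dimension $\ge d+3$ satisfies $(N_d)$.
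\item[c)] If a $k$-variety $V$ fails $(N)$, then it dominates a positive-dimensional variety of general type over $k$ itself.
\end{itemize}
\end{lemma}

\begin{proof}
The geometric assertions may be checked over $\cc$.

a) Let $Z\dashrightarrow W$ be dominant, with $W$ of general type and $\dim W\le d$. By (B1), the image of a very general fiber of $Z\to Y$ is of general type, hence a point. So the map factors through $Y$, and $W$ is a point.

b) Let $g:Y\dashrightarrow W$ be dominant, with $W$ smooth, projective, of general type and of dimension $j\in[1,d]$. The map $g$ is defined outside codimension $2$, and $\operatorname{Pic}Y=\mathbb Z\cdot\mathcal O(1)$. So $g^*\omega_W$ extends to a line bundle $\mathcal O(a)$ with a nonzero map to $\Omega^j_Y$. A positive power of it has a section, so $a\ge0$. Thus $H^0(Y,\Omega_Y^j)\neq0$ with $0<j<\dim Y$, contradicting the Lefschetz hyperplane theorem.

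c) Let $g:V_{k'}\dashrightarrow W$ be such a map over a finite Galois extension $k'/k$, and let $g_1,\dots,g_s$ be its conjugates. Let $W_j$ be the closure of the image of $(g_1,\dots,g_j)$. By (B1), the components of a very general fiber of $W_j\to W_{j-1}$ are of general type. By Stein factorization, (B1) and induction, $W_s$ is of general type. Its function field is a $\Gal(k'/k)$-stable subfield of $k'(V)$ containing $k'$, and so descends to $k$.
\end{proof}

\subsection{Heat kernels}\label{sec:heat}

By an \emph{admissible space} of dimension $N$ we mean a compact $\mathrm{RCD}(0,N)$ space $M$ with a probability measure $dx$, together with an open subset $M^\circ$ of full measure on which $M$ is a smooth Riemannian $N$-manifold and $dx$ is a multiple of the volume. Closed manifolds with $\mathrm{Ric}\ge0$ are admissible. We need the following singular examples.

\begin{prop}[{\cite[\S7]{EGZ}, \cite[Corollary 1.2]{GSS}}]\label{prop:rcd}
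Let $X$ be a complex projective klt variety with $K_X\sim_\qq0$. Every ample class contains a unique K\"ahler current with bounded local potentials which is a smooth Ricci-flat metric on $X_{\rm reg}$. The metric completion of $X_{\rm reg}$, with the volume measure extended by zero, is a compact $\mathrm{RCD}(0,2\dim X)$ space.
\end{prop}

Let $P_t=e^{t\Delta}$ be the heat semigroup of an admissible space and $k_t(y,x)$ its kernel. For Lipschitz $\varphi$, the following hold at every point of $M^\circ$ \cite{AGS}:
\begin{gather}
|\nabla P_t\varphi|^2\le P_t|\nabla\varphi|^2,\label{eq:BE}\\
2t|\nabla P_t\varphi|^2\le P_t(\varphi^2)-(P_t\varphi)^2\le 2t\,P_t|\nabla\varphi|^2.\label{eq:poinc}
\end{gather}
The kernel is symmetric, continuous and positive, and $k_t(y,x)=\sum_je^{-\lambda_jt}\phi_j(y)\phi_j(x)$. The eigenfunctions $\phi_j$ are smooth on $M^\circ$. Their sup norms and Lipschitz constants are polynomially bounded in $\lambda_j$, while $\lambda_j$ grows at least like a power of $j$ \cite[Appendix]{AHPT}. Hence, locally uniformly in $t>0$, the kernel is bounded below, and it and its time derivatives remain bounded after applying $\nabla_x$, $\nabla_y$ or $\nabla_x\nabla_y$. This justifies all differentiations under the integral sign and integrations by parts below.

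\subsection{Entropy}

Write $\HH$ for Shannon entropy. The \emph{Ruzsa distance} of two probability distributions $\mu,\mu'$ on a finite abelian group is
$$\dist(\mu,\mu')=\HH(g-g')-\tfrac12\HH(g)-\tfrac12\HH(g'),$$
where $g,g'$ are independent with laws $\mu,\mu'$. It is symmetric and nonnegative, and it satisfies the triangle inequality. For the uniform distribution $u_H$ on a subgroup $H$, one has
\begin{equation}\label{eq:unif}
2\dist(\mu,u_H)=2\HH(g\bmod H)+\log|H|-\HH(g).
\end{equation}

\begin{prop}[{\cite[Theorem 1.3]{GGMT}}]\label{prop:pfr}
There is an absolute constant $C_0$ such that, for every distribution $\mu$ on $(\mathbb Z/p)^n$, some subgroup $H$ satisfies $\dist(\mu,u_H)\le C_0p^3\dist(\mu,\mu)$.
\end{prop}

We also use Frullani's formula: for $u$ bounded and monotone on $(0,\infty)$ and $a>0$,
\begin{equation}\label{eq:frul}
\int_0^\infty\big(u(aT)-u(T)\big)\frac{dT}T=\big(u(\infty)-u(0^+)\big)\log a.
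\end{equation}

\section{Two obstructions to small parametric dimension}\label{sec:obs}

\subsection{Statement of the obstructions}

The first result will force a parametrizing family to contain an invariant subvariety satisfying $(N)$. The second shows that such a subvariety has large dimension.

\begin{theorem}\label{thm:hit}
Let $K$ be a number field satisfying {\rm(BL)}, $B$ a $K$-rational variety, and $f:X\to B$ a morphism of finite type. If $B(K)\setminus f(X(K))$ is thin, then the generic fiber of $f$ contains a $K(B)$-subvariety satisfying $(N)$.
\end{theorem}

For generically finite $f$ such a subvariety is a rational section, and one recovers Hilbert's irreducibility theorem.

\begin{theorem}\label{thm:rank}
There is an absolute constant $C$ with the following property. If $(\mathbb Z/p)^n$ acts faithfully by birational maps on a complex variety $V$ satisfying $(N)$, then $n\le Cp^6\dim V$.
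\end{theorem}

We prove Theorem \ref{thm:hit} in Sections \ref{sec:bc} and \ref{sec:ind}. For Theorem \ref{thm:rank}, we first treat isometric actions on admissible spaces, in Sections \ref{sec:conc} and \ref{sec:iso}, and then reduce to that case.

\subsection{Proof of Theorem \ref{thm:hit}. Part 1: Fibers of general type}\label{sec:bc}

Let $f:W\to\pp^m$, $m\ge1$, be a morphism of smooth projective $K$-varieties whose generic fiber is a positive-dimensional variety of general type. Put $K_f=K_{W/\pp^m}$, and write $H$ for pullbacks of the hyperplane class of $\pp^m$. For $m=1$ the next lemma is essentially contained in \cite[\S2]{Bre}.

\begin{lemma}\label{lem:big}
Either $K_f$ is big, or $W$ dominates a positive-dimensional variety of general type over $K$.
\end{lemma}

\begin{proof}
Choose $o\in\pp^m(K)$ such that $f$ is smooth over a neighborhood of $o$. Let $\widehat W$ be the blow-up of $W$ along the fiber $W_o$, with exceptional divisor $E$. Projection from $o$ gives a fibration $\widehat W\to\pp^{m-1}$. Its generic fiber $S$ is a smooth projective variety over $k=K(\pp^{m-1})$. It comes with a morphism $g:S\to\pp^1_k$ which has the same generic fiber as $f$ and has $E|_S=(W_o)_k$ as a smooth fiber. Put $\mathcal E_\nu=g_*\omega_{S/\pp^1}^{\otimes\nu}$.

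Suppose that all $\mathcal E_\nu$ are trivial, and let $R=\bigoplus_\nu H^0(\mathcal E_\nu)$. Then $R\otimes_kk(\pp^1)$ is the canonical ring of the generic fiber. Restriction maps $R$ to the canonical ring of $(W_o)_k$. This map is injective because $H^0(\mathcal E_\nu(-1))=0$, and then bijective by invariance of plurigenera \cite{Siu}. Hence $W_o$ is of general type, and the generic fiber of $f$ is birational to $W_o\otimes_KK(\pp^m)$. So $W$ dominates $W_o$.

Otherwise, by (B2), $\nu K_{S/\pp^1}-H$ is effective for some $\nu$. Since $K_{S/\pp^1}+aH$ is big for $a\gg0$, it follows that $K_{S/\pp^1}$ is big. Choose a rational $\eta\in(0,1)$ with $K_{S/\pp^1}-2\eta H$ big. Put $\Delta=(1-\eta)(E+H_0)$, where $H_0\subset\widehat W$ is the preimage of a general hyperplane. Then $(K_{\widehat W}+\Delta)|_S\sim_\qq K_{S/\pp^1}-2\eta H$ is big. By (B3), the class
$$K_{\widehat W/\pp^{m-1}}+\Delta\sim_\qq K_W+(m-1)E+m(H-E)+\Delta\sim_\qq K_f-\eta H-\eta E$$
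is pseudo-effective. Pushing forward, $K_f-\eta H$ is pseudo-effective on $W$. As $K_f+aH$ is big for $a\gg0$, so is $K_f$.
\end{proof}

Fix $r>m$. For general forms $Q_0,\dots,Q_m$ of degree $e$ on $\pp^r_K$, put
\begin{equation}\label{eq:gamma}
\Gamma=\{(b,u)\in\pp^m\times\pp^r:\ b_iQ_j(u)=b_jQ_i(u)\text{ for all }i,j\}.
\end{equation}
This is the blow-up of $\pp^r$ along $Q_0=\dots=Q_m=0$, so it is $K$-rational. The generic fiber of $\Gamma\to\pp^m$ is a smooth complete intersection of dimension $r-m$.

\begin{lemma}\label{lem:bc}
Assume {\rm(BL)}. For all sufficiently large $e$ and general $Q_i$, the scheme $W_\Gamma=W\times_{\pp^m}\Gamma$ is a variety whose $K$-points are not dense.
\end{lemma}

\begin{proof}
The tuples $(Q_i)$ generate the rank $m$ bundle $f^*T_{\pp^m}(-1)\boxtimes\mathcal O(e)$ on $W\times\pp^r$, and $W_\Gamma$ is the zero scheme of a general one. By Bertini's theorem it is smooth of codimension $m$. Its fibers over $W$ are cut out by $m<r$ equations in $\pp^r$, so they are nonempty and geometrically connected. Thus $W_\Gamma$ is a variety dominating $W$. By Lemma \ref{lem:big} and (BL), we may assume that $K_f$ is big.

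Choose a rational $\epsilon\in(0,1)$ with $K_f-\epsilon H$ big, and let $H'$ be the hyperplane class of $\pp^r$. On $W_\Gamma$ the tuple $(Q_i)$ is a nonzero section of $\mathcal O(eH'-H)$. By adjunction,
\begin{align*}
K_{W_\Gamma}&=K_W+H+(me-r-1)H'\\
&=(K_f-\epsilon H)+(m-\epsilon)(eH'-H)+(\epsilon e-r-1)H'.
\end{align*}
If $\epsilon e>r+1$, the first and last terms have big sum, and the middle term is effective. So $W_\Gamma$ is of general type, and (BL) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hit}. Part 2: Arbitrary fibers}\label{sec:ind}

We argue by induction on the dimension $d$ of the generic fiber $X_\eta$, for all $B$ at once. Since $B(K)$ is not thin, $X_\eta$ is nonempty. The statement is trivial if $B$ is a point and is unaffected by shrinking $B$. So let $B$ be open in $\pp^m$, $m\ge1$.

Stratify $X$ into smooth irreducible locally closed pieces. Suppose a piece does not dominate $B$, or its generic fiber is not geometrically irreducible. Then it maps into a proper closed subset, or its map to $B$ factors through an irreducible finite cover of degree $>1$. Either way its $K$-points have thin image, and we discard it. We may thus assume $X=\coprod X_j$, where each $X_{j,\eta}$ is a variety of dimension $\le d$.

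If some $X_{j,\eta}$ satisfies $(N)$, we are done; this settles $d=0$. Otherwise Lemma \ref{lem:N}c) gives dominant rational maps $X_j\dashrightarrow W_j$ over $\pp^m$, with $W_j\to\pp^m$ as in Section \ref{sec:bc}. Take $r=m+d+3$, and choose $\Gamma$ such that Lemma \ref{lem:bc} holds for all $W_j$.

Exactly one component of $X_j\times_{\pp^m}\Gamma$ dominates $\Gamma$. It dominates $(W_j)_\Gamma$, so its $K$-points are not dense. Hence the closure $X'$ of the $K$-points of $X\times_{\pp^m}\Gamma$ has generic fiber of dimension $<d$ over $\Gamma$. The points of $\Gamma(K)$ which do not lift to $X'(K)$ lie over a thin subset of $\pp^m(K)$. They form a thin set, since $\Gamma\to\pp^m$ has geometrically irreducible generic fiber. By induction, the generic fiber of $X'\to\Gamma$ contains a subvariety satisfying $(N)$.

Let $Y$ be the generic fiber of $\Gamma\to\pp^m$, and let $Z'\subseteq X_\eta\times_{K(B)}Y$ be the closure of this subvariety. Then $Z'$ is a $K(B)$-variety, and it satisfies $(N_d)$ by Lemma \ref{lem:N}a) and b). The closure of its image in $X_\eta$ satisfies $(N_d)$ and has dimension $\le d$, so it satisfies $(N)$. \qed

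\subsection{Proof of Theorem \ref{thm:rank}. Part 1: Concavity of entropy}\label{sec:conc}

Let $M$ be an admissible space of dimension $N$. Let $A$ be a finite abelian group of measure-preserving isometries which preserves $M^\circ$ and acts freely on it. Put $\Lambda=\log|A|$. For $H\le A$ and $y\in M^\circ$, define
\begin{gather*}
k^H_t(y,x)=\frac1{|H|}\sum_{g\in H}k_t(y,gx),\qquad \sigma^H_t(y,x)=\nabla_y\log k_t^H(y,x),\\
J^H_t(y)=2t\int\sigma^H_t\otimes\sigma^H_t\;k_t(y,x)\,dx.
\end{gather*}
The kernel $k_t^H$ is symmetric and solves the heat equation in each variable. When integrating an $H$-invariant function of $x$, one may interchange $k_t$ and $k^H_t$. We view the Fisher metric $J_t^H(y)$ as a symmetric endomorphism of $T_yM^\circ$, and omit the superscript from $\sigma$ and $J$ when $H=A$. Put
$$\delta(t)=\int\tr J_t(y)\,dy,\qquad D(t)=-t\delta'(t).$$
For the inequalities in part a) below, compare \cite{Ge,CK}.

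\begin{lemma}\label{lem:fisher}
\begin{itemize}
\item[a)] One has $0\le J^H_t\le1$ and $\partial_tJ_t^H\le0$. In particular, $\delta$ is nonincreasing, $0\le\delta\le N$, and $\int_0^\infty D(t)\,dt/t\le N$.
\item[b)] For $s,t>0$, one has $\int\tr(J_sJ_t)\,dy\ge\delta(s+t)-D(s+t)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Fix $y$ and $\xi\in T_yM^\circ$, and put $\varphi(x)=2t\langle\sigma^H_t(y,x),\xi\rangle$. At the point $y$,
\begin{equation}\label{eq:phi}
\begin{gathered}
P_t\varphi=0,\qquad P_t(\varphi^2)=2t\langle J^H_t\xi,\xi\rangle,\qquad\nabla P_t\varphi=J_t^H\xi,\\
P_t|\nabla\varphi|^2=\langle(J^H_t-t\,\partial_tJ^H_t)\xi,\xi\rangle.
\end{gathered}
\end{equation}
The first three identities follow from the definitions. For the last, note that $v=k_t^H(y,\cdot)$ and $u=\langle\nabla_yk_t^H(y,\cdot),\xi\rangle$ solve the heat equation, so that
$$\partial_t\frac{\langle J_t^H\xi,\xi\rangle}{2t}=\partial_t\int\frac{u^2}v\,dx=-2\int v\,\Big|\nabla\frac uv\Big|^2dx=-\frac{P_t|\nabla\varphi|^2}{2t^2}.$$
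The two inequalities in \eqref{eq:poinc} now read $(J^H_t)^2\le J^H_t$ and $\partial_tJ^H_t\le0$.

b) Put $\tau=s+t$. Choose $y$ at random with law $dy$. Given $y$, choose $z$ and $x$ independently, with densities $k_s(y,\cdot)$ and $k_t(y,\cdot)$. Then $(z,x)$ has density $k_\tau$. Consider
$$u=\langle\sigma_s(y,z),\sigma_t(y,x)\rangle,\qquad a=\log k^A_\tau(z,x).$$
We have $4st\,\ee u^2=\int\tr(J_sJ_t)\,dy$. Since $\int\langle\nabla_yk_s^A(y,z),\nabla_yk_t^A(y,x)\rangle\,dy=-\Delta_zk^A_\tau(z,x)$,
$$\ee(ua)=-\iint a\,\Delta_zk_\tau^A\,dz\,dx=\frac{\delta(\tau)}{2\tau}.$$
Let $\ee_z,\ee_x$ denote averaging over $z$, resp.\ $x$, for fixed $y$, and put $a^\circ=(1-\ee_z)(1-\ee_x)a$. As $\ee_zu=\ee_xu=0$, we have $\ee(ua^\circ)=\ee(ua)$. Apply the right-hand inequality of \eqref{eq:poinc} first in $z$ and then in $x$. With the last identity of \eqref{eq:phi}, this gives
$$\ee (a^\circ)^2\le4st\,\ee|\nabla_x\nabla_za|^2=\frac{st}{\tau^2}\big(\delta(\tau)+D(\tau)\big).$$
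Now use $\ee u^2\ge2\lambda\,\ee(ua^\circ)-\lambda^2\,\ee(a^\circ)^2$ with $\lambda=\tau/(2st)$.
\end{proof}

Fix a Borel fundamental domain $\Omega$ for $A$ in $M^\circ$. Write a random point $x$ with density $k_t(y,\cdot)$ as $x=g\omega$, with $g\in A$ and $\omega\in\Omega$. Put $\ell_H=\log(k_t^H/k_t^A)$ and
$$h_H(y,t)=\HH(g\bmod H\mid\omega)=\log[A:H]-\int\ell_H(y,x)\,k_t(y,x)\,dx.$$
Since $A$ is abelian, $h_H(\cdot,t)$ is $A$-invariant. Write $h_1$ when $H$ is trivial, and put $h(t)=\int h_1(y,t)\,dy$. Then
\begin{equation}\label{eq:limits}
h(0^+)=0,\qquad h(\infty)=\Lambda.
\end{equation}
Indeed, as $t\to0$, the point $x$ lies with probability tending to $1$ in a ball around $y$ whose translates are disjoint, and there $\omega$ determines $g$. As $t\to\infty$, the kernel tends uniformly to $1$.

\begin{lemma}\label{lem:h}
For $H\le A$, $y\in M^\circ$ and $\xi\in T_yM^\circ$, the following hold:
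\begin{itemize}
\item[a)] $0\le\partial_th_H\le\partial_th_1$;
\item[b)] $(\partial_t-\Delta_y)h_H=(\tr J^H_t-\tr J_t)/(2t)$;
\item[c)] $\langle\nabla_yh_H,\xi\rangle^2\le\partial_th_1\cdot\langle(1-J_t-t\,\partial_tJ_t)\xi,\xi\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to a constant, $h_H=-\int k_t^H\log k_t^H\,dx+\int k_t^A\log k_t^A\,dx$. For a positive solution $v$ of the heat equation, $(\partial_t-\Delta)(-v\log v)=v|\nabla\log v|^2$. Applying this in the variable $y$ gives b).

Now fix $y$ and take gradients in $x$. If $H\le H'$ and $\varphi$ is $H'$-invariant, then
\begin{equation}\label{eq:orth}
\int\big\langle\nabla\log(k_t^H/k_t^{H'}),\nabla\varphi\big\rangle\,k_t\,dx=\int\langle\nabla k_t^H-\nabla k_t^{H'},\nabla\varphi\rangle\,dx=0.
\end{equation}
Therefore
$$\partial_th_H=\int\big(|\nabla\log k_t^H|^2-|\nabla\log k_t^A|^2\big)k_t\,dx=\int|\nabla\ell_H|^2k_t\,dx.$$
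In the same way, $\partial_t(h_1-h_H)=\int|\nabla\log(k_t/k_t^H)|^2k_t\,dx$. This proves a).

For c), regard $\ell=\ell_H(y,\cdot)$ and $\varphi=2t\langle\sigma_t(y,\cdot),\xi\rangle$ as fixed functions of $x$. Since $\int\nabla_y\ell_H\,k_t\,dx=0$, we have $\nabla P_t\ell(y)=-\nabla_yh_H$. Apply \eqref{eq:BE} to $\varphi-\lambda\ell$, for $\lambda\in\mathbb R$. By \eqref{eq:phi} and \eqref{eq:orth},
$$|J_t\xi+\lambda\nabla_yh_H|^2\le\langle(J_t-t\,\partial_tJ_t)\xi,\xi\rangle+\lambda^2\partial_th_H.$$
The left side is at least $2\langle J_t\xi+\lambda\nabla_yh_H,\xi\rangle-|\xi|^2$. Hence
$$2\lambda\langle\nabla_yh_H,\xi\rangle\le\lambda^2\partial_th_H+\langle(1-J_t-t\,\partial_tJ_t)\xi,\xi\rangle$$
for all $\lambda$. Together with a), this gives c).
\end{proof}

The right side of c) does not involve $H$. This lets us prove that entropy is nearly concave in $\log t$, even when the subgroup depends on the starting point.

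\begin{lemma}\label{lem:concave}
There are an absolute constant $C_1$ and a function $\varepsilon\ge0$ on $(0,\infty)$ with
$$\int_0^\infty\varepsilon(T)\,\frac{dT}T\le C_1\big(N+\sqrt{N\Lambda}\big)$$
such that the following holds. For every Borel family of subgroups $H(z)\le A$, $z\in M^\circ$, the function $\theta(t)=\int h_{H(z)}(z,t)\,dz$ satisfies
$$\theta(2T)-2\theta(T)+\theta(T/2)\le\varepsilon(T)\qquad\text{for all }T>0.$$
\end{lemma}

\begin{proof}
Put $\theta(s,t)=\iint h_{H(z)}(y,t)\,k_s(y,z)\,dy\,dz$, which tends to $\theta(t)$ as $s\to0$. By $A$-invariance in $y$, we may replace $k_s$ by $k_s^A$. Thus
$$\partial_s\theta=-\iint\langle\nabla_yh_{H(z)}(y,t),\sigma_s(y,z)\rangle\,k^A_s(y,z)\,dy\,dz.$$
Lemma \ref{lem:h}c) and the Cauchy--Schwarz inequality give
$$|\partial_s\theta|^2\le\frac{h'(t)}{2s}\int\tr\big(J_s(1-J_t-t\,\partial_tJ_t)\big)\,dy.$$
By Lemma \ref{lem:fisher}, the integral is at most
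$$R(s,t)=\delta(s)-\delta(s+t)+D(s+t)+D(t).$$
So $|\partial_s\theta|\le b(s,t):=\big(h'(t)R(s,t)/(2s)\big)^{1/2}$.

By Lemma \ref{lem:h}b),
$$\partial_t\theta=\partial_s\theta+\frac{e(s,t)-\delta(t)}{2t},\qquad e(s,t)=\iint\tr J^{H(z)}_t(y)\,k_s(y,z)\,dy\,dz,$$
and $e(s,t)$ is nonincreasing in $t$ by Lemma \ref{lem:fisher}a). Take $s=T$, and subtract the integral of this identity over $[T/2,T]$ from its integral over $[T,2T]$. The contribution of $e$ is $\le0$. Then pass from $s=T$ to $s=0$ using $|\partial_s\theta|\le b$. This yields the required inequality with
\begin{align*}
\varepsilon(T)={}&\delta(T/2)-\delta(2T)+\int_{T/2}^{2T}b(T,t)\,dt\\
&+\int_0^T\big(b(s,2T)+2b(s,T)+b(s,T/2)\big)\,ds.
\end{align*}

It remains to integrate against $dT/T$. By \eqref{eq:frul}, the terms in $\delta$ contribute at most $N\log4$. In the other terms substitute $s=\alpha T$ and $t=\beta T$, where $0<\alpha\le1$ and $1/2\le\beta\le2$. By Cauchy--Schwarz, \eqref{eq:limits}, \eqref{eq:frul} and Lemma \ref{lem:fisher}a),
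\begin{align*}
\Big(\int_0^\infty T\,b(\alpha T,\beta T)\frac{dT}T\Big)^2&\le\int_0^\infty h'(\beta T)\,dT\cdot\int_0^\infty\frac{R(\alpha T,\beta T)}{2\alpha}\frac{dT}T\\
&\le N\Lambda\,\frac{2+\log(1+\beta/\alpha)}{2\alpha\beta}.
\end{align*}
The square root of the last fraction is integrable over $0<\alpha\le1$, uniformly in $\beta$. The bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}. Part 2: Isometric actions}\label{sec:iso}

\begin{prop}\label{prop:iso}
If $A=(\mathbb Z/p)^n$ in the setting of Section \ref{sec:conc}, then $\Lambda\le C_2p^6N$ for an absolute constant $C_2$.
\end{prop}

\begin{proof}
Fix $T>0$. Given $y$, let $x=g\omega$ and $x'=g'\omega'$ be independent, each with density $k_T(y,\cdot)$. Let $\mu_\omega$ be the law of $g$ given $\omega$, and put
$$\rho(y)=\ee\dist(\mu_\omega,\mu_{\omega'})=\HH(g'-g\mid\omega,\omega')-h_1(y,T).$$
We claim that
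\begin{equation}\label{eq:doubling}
\int\rho(y)\,dy\le h(2T)-h(T).
\end{equation}
Let $y$ also be random, with law $dy$. Then $(x,x')$ has the density $k_{2T}$, which is invariant under the diagonal action of $A$. So $g$ is independent of $(g'-g,\omega,\omega')$, and
$$\HH(g'-g\mid\omega,\omega',y)\le\HH(g'-g\mid\omega,\omega')=\HH(g'\mid x,\omega')=h(2T).$$
This proves \eqref{eq:doubling}.

For fixed $y$, choose $\omega_0$ with $\ee\dist(\mu_\omega,\mu_{\omega_0})\le\rho(y)$. The triangle inequality gives $\dist(\mu_{\omega_0},\mu_{\omega_0})\le2\rho(y)$. By Proposition \ref{prop:pfr} and the triangle inequality again, some subgroup $H$ satisfies $\ee\dist(\mu_\omega,u_H)\le(1+2C_0p^3)\rho(y)$. Put $\kappa=\lceil2+4C_0p^3\rceil$. By \eqref{eq:unif},
\begin{equation}\label{eq:H}
2h_H(y,T)+\log|H|\le h_1(y,T)+\kappa\rho(y).
\end{equation}
Order the subgroups of $A$, and let $H(y)$ be the first one minimizing the left side. This is a Borel family satisfying \eqref{eq:H}. Let $\theta$ be the function attached to it in Lemma \ref{lem:concave}.

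Put $q=2\kappa$. We always have $h_H\ge0$ and $h_H\ge h_1-\log|H|$. With \eqref{eq:H} and \eqref{eq:doubling}, this gives
$$\theta(2^qT)-2\theta(T)+\theta(2^{-q}T)\ge h(2^qT)-h(T)-\kappa\big(h(2T)-h(T)\big).$$
The left side is the sum, over $|j|<q$, of the second differences of $\theta$ at $2^jT$ with weights $q-|j|$. So Lemma \ref{lem:concave} yields
$$h(2^qT)-h(T)-\kappa\big(h(2T)-h(T)\big)\le\sum_{|j|<q}(q-|j|)\,\varepsilon(2^jT).$$
This holds for every $T$ and no longer involves the subgroups. Integrate it against $dT/T$. As $h$ is monotone, \eqref{eq:frul} and \eqref{eq:limits} give
$$\kappa\Lambda\log2\le4\kappa^2C_1\big(N+\sqrt{N\Lambda}\big).$$
Hence $\Lambda=O(\kappa^2N)=O(p^6N)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}: General case}\label{sec:general}

Put $A=(\mathbb Z/p)^n$. We use induction on $\dim V$, the case of a point being trivial. We may assume that $V$ is smooth and projective and that the action is regular.

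If $V$ is uniruled, let $V\dashrightarrow V'$ be its maximal rationally connected fibration. Otherwise $K_V$ is pseudo-effective \cite{BDPP}, so $V$ has nonnegative Kodaira dimension by (B4), and we let $V\dashrightarrow V'$ be the Iitaka fibration. Since $V$ is not of general type, $\dim V'<\dim V$ in both cases. The fibration is canonical, so $A$ acts birationally on $V'$, with some kernel $A_0$. As $V'$ satisfies $(N)$, the rank of $A/A_0$ is at most $Cp^6\dim V'$.

The group $A_0$ acts faithfully and regularly on a suitable smooth projective model $Z$ of a very general fiber. It suffices to bound its rank by $Cp^6\dim Z$. If $Z$ is rationally connected, (B5) does so.

Otherwise $Z$ has Kodaira dimension $0$. Let $Y=Z/A_0$, and let $\Delta$ be the branch divisor with the coefficients for which $K_Y+\Delta$ pulls back to $K_Z$. Then $(Y,\Delta)$ is klt of Kodaira dimension $0$. By (B4), there is a birational map $Y\dashrightarrow Y'$ extracting no divisors such that the image pair $(Y',\Delta')$ is projective and klt with $K_{Y'}+\Delta'\sim_\qq0$. Let $X$ be the normalization of $Y'$ in $\cc(Z)$. As no divisor was extracted, $K_X$ is the pullback of $K_{Y'}+\Delta'$. Thus $X$ is klt with $K_X\sim_\qq0$, and $A_0$ acts on it regularly and faithfully.

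Apply Proposition \ref{prop:rcd} to an $A_0$-invariant ample class. By uniqueness, the Ricci-flat metric is $A_0$-invariant. After normalizing the measure, its completion is an admissible space of dimension $2\dim Z$, where $M^\circ$ is the locus in $X_{\rm reg}$ on which $A_0$ acts freely. Proposition \ref{prop:iso} gives $\log|A_0|\le2C_2p^6\dim Z$. The theorem follows with $C=\max(2,\,2C_2/\log2)$. \qed

\section{Proof of the main results}\label{sec:proof}

We deduce Theorems \ref{thm:main} and \ref{thm:sn} from the following stronger statement, which puts no restriction on the Galois groups of the parametrizing extensions.

\begin{theorem}\label{thm:strong}
Let $K$ be a number field satisfying {\rm(BL)}, and let $A$ be a finite group containing $(\mathbb Z/p)^n$. Let $T$ be a quasi-projective $K$-variety satisfying $(N_d)$, with a free $A$-action such that $B=T/A$ is $K$-rational. Let $E_i/F_i$ be finitely many Galois extensions of transcendence degree $\le d$ over $K$. Suppose that, whenever the fiber $T_b$ over $b\in B(K)$ is the spectrum of a field, this field is a specialization of some $E_i/F_i$. Then $n\le Cp^6d$.
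\end{theorem}

\begin{proof}
Take $U$ as in Lemma \ref{lem:model}, and consider $f:X=(U\times T)/A\to B$. The $K$-points of $X$ over $b$ are the equivariant morphisms $T_b\to U$. By Hilbert's irreducibility theorem, $T_b$ is the spectrum of a field for all $b$ outside a thin set. Hence $B(K)\setminus f(X(K))$ is thin.

By Theorem \ref{thm:hit}, the generic fiber of $f$ contains a subvariety satisfying $(N)$. Let $Z$ be its closure in $X$, and let $\widetilde Z=Z\times_BT$ be the preimage of $Z$ in $U\times T$. As $\widetilde Z$ is \'etale over $Z$, it is reduced and all its components dominate $T$. Its generic fiber over $T$ is a variety satisfying $(N)$. So $\widetilde Z$ is an $A$-stable $K$-variety, and it satisfies $(N_d)$ by Lemma \ref{lem:N}a).

The closure $V$ of its image in $U$ is an $A$-stable variety of dimension $\le d$ satisfying $(N_d)$, hence $(N)$. The action of $A$ on $V$ is free, so Theorem \ref{thm:rank} applies to $V_\cc$.
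\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A=(\mathbb Z/p)^n$. By \cite[\S4.2]{Ser}, there is a torus $T$ over $K$ with $A\le T(K)$ such that $T/A$ is quasi-trivial, hence $K$-rational. Being geometrically rational, $T$ satisfies $(N)$. The extensions in (P) specialize to every Galois extension of $K$ with group $A$. Theorem \ref{thm:strong} gives $n\le Cp^6\pd_K(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sn}]
Let $S_n$ act on the open set $T\subset\mathbb A^n$ of points with distinct coordinates. Then $T/S_n$ is open in $\mathbb A^n$. Since $S_n$ contains $(\mathbb Z/2)^{\lfloor n/2\rfloor}$, Theorem \ref{thm:strong} gives $\lfloor n/2\rfloor\le64Cd$.
\end{proof}

\appendix
\section{An application: The solutions of a Grunwald problem}\label{app}

By \cite{KN1}, two parameters suffice to produce one solution of each Grunwald problem for $S_n$ outside a finite set of primes. In contrast, producing all solutions of a single problem takes linearly many.

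\begin{theorem}
Let $K$ be a number field satisfying {\rm(BL)}, and let $\mathcal S$ be a finite set of primes of $K$. For each $\fp\in\mathcal S$, let $L^{(\fp)}/K_\fp$ be a Galois extension with group embedding into $S_n$. Suppose that every Galois extension of $K$ with group $S_n$ and these completions is a specialization of one of finitely many Galois extensions of transcendence degree $\le d$. Then $\lfloor n/2\rfloor\le64Cd$.
\end{theorem}

\begin{proof}
Let $T\to B\subset\mathbb A^n$ be as in the proof of Theorem \ref{thm:sn}, so that $B$ is the space of monic separable polynomials of degree $n$. By Krasner's lemma, those with splitting field $L^{(\fp)}$ form a nonempty open set $\mathcal U_\fp\subseteq B(K_\fp)$. By weak approximation, some $(b_1,\dots,b_n)\in B(K)$ lies in every $\mathcal U_\fp$.

Put $r=n+d+3$. Let $Q$ be the norm form of an extension of $K$ of degree $r+1$ in which all $\fp\in\mathcal S$ are inert. It has no zero on the compact spaces $\pp^r(K_\fp)$. Choose general forms $(Q_0,\dots,Q_n)$ over $K$ which are $\fp$-adically close to $(Q,b_1Q,\dots,b_nQ)$ for all $\fp\in\mathcal S$, and define $\Gamma$ by \eqref{eq:gamma} with $m=n$. Then $\Gamma(K)$ maps into each $\mathcal U_\fp$.

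The variety $T'=T\times_{\pp^n}\Gamma$ satisfies $(N_d)$ by Lemma \ref{lem:N}a) and b), and $T'/S_n$ is open in the rational variety $\Gamma$. Every field occurring as a fiber of $T'$ over a $K$-point has the prescribed completions. Apply Theorem \ref{thm:strong} to $T'$.
\end{proof}

\begin{thebibliography}{GGMT}
\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).
\bibitem[AHPT]{AHPT} L. Ambrosio, S. Honda, J. Portegies, D. Tewodrose, \emph{Embedding of $\mathrm{RCD}^*(K,N)$ spaces in $L^2$ via eigenfunctions}, J. Funct. Anal. 280 (2021).
\bibitem[BP]{BP} B. Berndtsson, M. P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
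\bibitem[Bre]{Bre} G. Bresciani, \emph{A higher dimensional Hilbert irreducibility theorem}, arXiv:2101.01090.
\bibitem[BR]{BR} J. Buhler, Z. Reichstein, \emph{On the essential dimension of a finite group}, Compositio Math. 106 (1997).
\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[CK]{CK} B. Chow, R. Koirala, \emph{The Fisher metric of the Ricci flow heat kernel}, arXiv:2608.14478.
\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[Ge]{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
\bibitem[GGMT]{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.
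\bibitem[GHMS]{GHMS} T. Graber, J. Harris, B. Mazur, J. Starr, \emph{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[GSS]{GSS} B. Guo, J. Song, J. Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.
\bibitem[HJL]{HJL} Z. Hu, Y. Ji, K. Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.
\bibitem[KW]{KW} V. Kapovitch, B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem[KZ]{KZ} J. Koll\'ar, Z. Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.
\bibitem[KL]{KL} J. K\"onig, F. Legrand, \emph{Non-parametric sets of regular realizations over number fields}, J. Algebra 497 (2018).
\bibitem[KLN]{KLN} J. K\"onig, F. Legrand, D. Neftin, \emph{On the local behaviour of specializations of function field extensions}, arXiv:1709.03094.
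\bibitem[KN1]{KN1} J. K\"onig, D. Neftin, \emph{The local dimension of a finite group over a number field}, arXiv:2007.05383.
\bibitem[KN2]{KN2} J. K\"onig, D. Neftin, \emph{The Hilbert--Grunwald specialization property over number fields}, arXiv:2112.15467.
\bibitem[OAI]{OAI} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026.
\bibitem[SZ]{SZ} J. Santos-Rodr\'iguez, S. Zamora, \emph{On fundamental groups of RCD spaces}, J. Reine Angew. Math. 799 (2023).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Topics in Galois Theory}, Jones and Bartlett, 1992.
\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[Unif]{Unif} \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.
\bibitem[Vie]{Vie} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).
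\end{thebibliography}
\end{document}
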